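\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\eucl}{\gamma_{\mathrm{eucl}}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ddb}{i\partial\bar\partial}

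\title[Bounded Ricci Curvature and Cobordism]{Noncollapsed Manifolds with Bounded Ricci Curvature may lie in any Cobordism Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every oriented cobordism class of dimension $n\geq5$ contains a simply connected manifold with $|\Ric|\leq n-1$, $\diam\leq D(n)$ and $\vol\geq v(n)>0$. Thus the bounds that give diffeomorphism finiteness in dimension four control no Pontryagin number in higher dimensions, and not even the signature. The examples come from iterated resolutions of orbifolds by bundles of Calabi spaces. We prove that such a resolution preserves two-sided Ricci bounds up to an arbitrarily small error, however strongly the bundle is twisted.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{CN}, Cheeger and Naber studied the class $\cM(n,D,v)$ of closed, connected Riemannian $n$-manifolds with
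\[
 |\Ric|\leq n-1,\qquad \diam\leq D,\qquad \vol\geq v>0,
\]
and proved that it contains only finitely many diffeomorphism types if $n=4$. They point out that this cannot be expected in general, in view of examples of Hein and Naber with unbounded third Betti number. One is led to ask which topological invariants remain under control, compare \cite[Section 9]{CN} and \cite[Question 6.6]{We}.

Characteristic numbers are natural candidates, because they are curvature integrals. They are bounded if one also bounds the $L^{n/2}$-norm of the curvature from above \cite{AC} or the injectivity radius from below \cite{Lu}, and Jiang and Naber \cite{JN} bound the $L^2$-norm of the curvature on $\cM(n,D,v)$ in every dimension. To our knowledge, it has remained open whether $\cM(n,D,v)$ meets only finitely many cobordism classes.

Our main result is that, for suitable $D$ and $v$, it meets all of them.

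\begin{thmx}\label{thm:A}
For every $n\geq5$ there are $D,v>0$, depending only on $n$, such that every class in the oriented cobordism group $\Omega_n$ is represented by a simply connected manifold in $\cM(n,D,v)$.
\end{thmx}

The statement is false for $n=4$ by the theorem of Cheeger and Naber. Its content lies in the dimensions $n=4k\geq8$, since $\Omega_n$ is finite otherwise. The construction also covers the Euler characteristic.

\begin{corx}\label{cor:B}
For every even $n\geq6$ there are $D,v>0$ such that no non-zero rational linear combination of the Euler characteristic and the Pontryagin numbers is bounded on the simply connected manifolds in $\cM(n,D,v)$. In particular, the signature is unbounded if $n=4k\geq8$.
\end{corx}

Unbounded Pontryagin numbers were known when one of the hypotheses is dropped. Perelman \cite{Pe} constructed noncollapsed metrics of positive Ricci curvature on arbitrarily long connected sums of $\CP^2$; these have no uniform upper Ricci bound. Extending work of Dessai and Tuschmann \cite{DT}, Kotschick \cite{Ko} showed that only the multiples of the signature are bounded in non-negative sectional curvature; these examples collapse. If we leave the signature aside, our examples can be chosen almost Einstein and with bounded Betti numbers.

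\begin{thmx}\label{thm:C}
For every $k\geq2$ there are $v,b>0$ such that the following holds for all $\varepsilon>0$. A rational linear combination of Pontryagin numbers is bounded on the closed, simply connected $4k$-manifolds with
\[
 (1-\varepsilon)g\leq\Ric_g\leq(1+\varepsilon)g,\qquad \vol\geq v,\qquad \textstyle\sum_jb_j\leq b
\]
if and only if it is a multiple of the signature.
\end{thmx}

Both theorems rest on a general result about resolutions. Let a finite cyclic group $G$ act on a closed, connected manifold $X$. Let $\Z_m\leq G$ be a subgroup of prime order whose fixed set $Z$ is non-empty and has codimension $2m$ everywhere. Let $J$ be a $G$-invariant complex structure on the normal bundle $\nu$ of $Z$ for which $\Z_m$ acts by scalars. Replacing each normal cone $\C^m/\Z_m$ in $X/\Z_m$ by its blow-up $\mathcal O_{\CP^{m-1}}(-m)$ gives a closed manifold $X_J$ with an action of $G/\Z_m$. Up to equivariant diffeomorphism, it depends only on the homotopy class of $J$.

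\begin{thmx}[Resolution Theorem]\label{thm:D}
Let $g$ be a $G$-invariant metric on $X$ with $\lambda g\leq\Ric_g\leq\Lambda g$. For every $\varepsilon>0$ there is a $G/\Z_m$-invariant metric $\hat g$ on $X_J$ that agrees with $g$ outside the $\varepsilon$-neighbourhood of $Z$ and satisfies
\[
 (\lambda-\varepsilon)\hat g\leq\Ric_{\hat g}\leq(\Lambda+\varepsilon)\hat g,\qquad \diam\hat g\leq\diam g+\varepsilon .
\]
\end{thmx}

The bounds depend neither on $J$ nor on the curvature tensor of $g$. We may therefore twist $J$ as much as we like, and we may apply the theorem repeatedly. For exact Einstein metrics, the gluing is obstructed by the curvature along $Z$, as Biquard \cite{Bi} and Morteza and Viaclovsky \cite{MV} showed for isolated singularities. We use their description of the obstruction, and cancel it by changing the Weyl curvature near $Z$. After a logarithmic cut-off, a standard device (compare \cite{BH}), this change is as small as we wish in the Ricci tensor. For $S^4/\Z_2$, Ozuch \cite[Section 7.3]{Oz} obtained pinching in $L^p$ and asked about $L^\infty$; this is the case $X=S^4$ of Theorem \ref{thm:D}.

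Let us sketch how the cobordism classes arise. For $m=2$, the fibres are Eguchi--Hanson spaces, and these can be glued in with either orientation. Reversing the orientation along one component $\Sigma$ of $Z$ changes the cobordism class by an amount that depends only on $\Sigma$ and its normal bundle. We exploit this in two ways. First, we resolve part of a cyclic singularity with pull-backs of the twisted Eguchi--Hanson bundle over $S^2$, which Crowley, Goette and Hertl \cite{CGH} used to construct non-trivial families of $\mathrm G_2$-manifolds. The remaining singular set then has normal bundles with arbitrarily large characteristic numbers, and Theorem \ref{thm:C} follows. Secondly, we use Li's Calabi--Yau metric on $\C^3$ \cite{L1} to produce arbitrarily many components $\Sigma\cong\CP^2$. Each of them allows us to change the signature by two.

Theorem \ref{thm:A} has no literal analogue for spin cobordism, because the $\hat A$-genus of a spin manifold is controlled by a lower Ricci bound and the diameter \cite{Ga}. We do not determine which other numbers are bounded on spin manifolds, and we make no claim about exact Einstein metrics.

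\medskip\noindent\textbf{Outline of the Paper:}
Section \ref{sec:prelim} collects facts about Calabi spaces and cobordism. We prove the Resolution Theorem in Section \ref{sec:res} and compute the effect of reversing an Eguchi--Hanson bundle in Section \ref{sec:compare}. Section \ref{sec:twist} contains the twisted resolutions and the proof of Theorem \ref{thm:C}. In Section \ref{sec:lef} we construct Lefschetz fibrations with bounded Ricci curvature, and in Section \ref{sec:top} we deduce Theorem \ref{thm:A} and Corollary \ref{cor:B}.

\section{Preliminaries}\label{sec:prelim}

The material in this section is known. Let $\beta h=\delta h+\frac12d\tr h$ be the Bianchi operator and $\Delta_L$ the Lichnerowicz Laplacian. At a Ricci-flat metric, the linearisation $\Ric'$ of the Ricci tensor satisfies
\begin{equation}\label{eq:lin}
 \Ric'=\tfrac12\Delta_L-\delta^*\beta,\qquad \beta\Ric'=0,\qquad 2\beta\delta^*=\nabla^*\nabla,\qquad \beta\Delta_L=\nabla^*\nabla\beta ,
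\end{equation}
and $\tr\Delta_L=\nabla^*\nabla\tr$.

Let $m\geq2$ and $d=2m$. The total space $Y$ of $\mathcal O_{\CP^{m-1}}(-m)$ is a simply connected resolution of $\C^m/\Z_m$. Let $r\geq1$ be a smooth function on $Y$ that equals the Euclidean radius $|y|$ outside a compact set. We write $T=O(r^a)$ if $|\nabla^jT|\leq C_jr^{a-j}$ for all $j\geq0$. Calabi \cite{Ca} found a $\mathrm U(m)$-invariant Ricci-flat metric $\gamma=\eucl+O(r^{-d})$ on $Y$. We call any rescaling of $(Y,\gamma)$ a \emph{Calabi space}. For $m=2$ this is the Eguchi--Hanson space.

We use two standard facts about weighted H\"older spaces on $Y$, see \cite{Ba,LM}.
\begin{itemize}
\item[(W1)] Let $P$ be $\nabla^*\nabla$ or $\Delta_L$, and let $a\notin\Z$ or $2-d<a<0$. The image of $P\colon C^{j+2,\alpha}_a\to C^{j,\alpha}_{a-2}$ consists of the tensors that are $L^2$-orthogonal to all solutions of $Pu=0$ with $u=O(r^{2-d-a})$.
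\item[(W2)] A solution of $\nabla^*\nabla u=0$ with $u=O(r^{1/2})$ converges at infinity to a constant, $\Z_m$-invariant tensor on $\C^m$. If this limit is zero, then $u=0$ by the maximum principle.
\end{itemize}
In particular, $\nabla^*\nabla$ is bijective for $a=-1$ and surjective for $a=3/2$.

Let $\mathcal K$ be the space of decaying symmetric $2$-tensors in the kernel of $\Delta_L$. They are trace-free by (W2). Let $J_1$ be the complex structure of $\C^m$. If $m=2$, complete it to a quaternionic triple $J_1,J_2,J_3$. Put $e_0=dr$ and $e_i=J_i\,dr$.

\begin{prop}[{\cite[Section 1]{Bi}, \cite[Section 2]{MV}}]\label{prop:kernel}
If $m\geq3$, then $\mathcal K$ is spanned by a tensor
\[
 o_1=r^{-d}\bigl(m(e_0^2+e_1^2)-\eucl\bigr)+O(r^{-d-1}).
\]
If $m=2$, then $\mathcal K$ is spanned by $o_1$ and two further tensors
\[
 o_2=r^{-4}(e_1e_2+e_0e_3)+O(r^{-5}),\qquad o_3=r^{-4}(e_1e_3-e_0e_2)+O(r^{-5}).
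\]
\end{prop}

Finally, the groups $\Omega_n$ are finitely generated, and finite unless $4$ divides $n$. Let $s_k$ be the Pontryagin number given by $\sum x_i^{2k}$, where $\prod(1+x_i^2)$ is the total Pontryagin class. Any sequence of $4k$-manifolds, $k\geq1$, with $s_k\neq0$ generates $\Omega_*\otimes\Q$ as a polynomial ring, and the $\CP^{2k}$ form such a sequence \cite{MS}.

\section{Bundles of Calabi Spaces}\label{sec:res}

The aim of this section is to prove the Resolution Theorem. We allow slightly more general bundles than it requires, because we need them in Section \ref{sec:lef}.

\subsection{The Linearised Equation}
Equip $\R^p\times Y$ with the product metric $\gamma_0$. In this subsection, all tensors are invariant under the translations of $\R^p$. Let $\chi$ be a cut-off function that is supported in the end of $Y$ and equals $1$ near infinity.

\begin{lemma}\label{lem:linear}
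Let $E$ be a symmetric $2$-tensor on $\R^p\times Y$ with $\beta E=0$ and $\nabla E=O(r^{-2})$. Then $E=\Ric'(h)$ for some $h=O(r^2)$.
\end{lemma}

\begin{proof}
Integrating $\nabla E$ gives $E=F+O(r^{-1})$, where $F$ is a constant, $\Z_m$-invariant form on $\R^p\oplus\C^m$. By invariance, $F$ has no mixed part. Let $F^{\mathrm h}$ be its restriction to $\R^p$. The Euclidean operator $\Ric'$ sends $-|y|^2F^{\mathrm h}/d$ to the sum of $F^{\mathrm h}$ and a constant form on $\C^m$. Since $d\geq3$, every symmetric form on $\C^m$ is the Ricci contraction of an algebraic curvature tensor, and so it is the image under $\Ric'$ of a tensor that is quadratic in $y$. Hence $F$ is the image of a quadratic tensor $H_0$, which we average over $\Z_m$. After subtracting $\Ric'(\chi H_0)$, we may assume that $E=O(r^{-1})$.

Next, we solve $\frac12\Delta_Lh=E$. This equation splits into equations for functions, $1$-forms and symmetric $2$-tensors on $Y$. By (W1) with $a=3/2$, the only obstruction to a solution $h=O(r^{3/2})$ is the functional $o\mapsto\int_Y\langle E,o\rangle$ on $\mathcal K$.

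For an orthogonal complex structure $I$ on $\C^m$ that commutes with $\Z_m$, set
\[
 H_I=|y|^2\eucl-y\otimes y-(d-1)\,Iy\otimes Iy .
\]
The tensors $|y|^2\eucl$, $y\otimes y$ and $Iy\otimes Iy$ have Euclidean Laplacians $2d\,\eucl$, $2\eucl$, $2\eucl$ and divergences $2y$, $(d+1)y$, $-y$. So $H_I$ is harmonic, divergence-free and trace-free. On $Y$, it follows that $\Delta_L(\chi H_I)=O(r^{-d})$ and $\beta(\chi H_I)=O(r^{1-d})$. If $o\in\mathcal K$ has leading term $r^{-d}\bar o$, then Green's formula gives
\[
 \int_Y\langle\Delta_L(\chi H_I),o\rangle=(d+2)\int_{S^{d-1}/\Z_m}\bigl(\bar o(y,y)+(d-1)\,\bar o(Iy,Iy)\bigr).
\]
For $o=o_1$ and $I=J_1$, the integrand on the right is $d(m-1)\neq0$. For $m=2$, $o=\sum c_io_i$ and $I=\sum a_iJ_i$, it is the constant
\[
 c_1+3\bigl(c_1(2a_1^2-1)+c_2a_1a_2+c_3a_1a_3\bigr),
\]
which vanishes for all unit vectors $a$ only if $c=0$. Thus the tensors $\Delta_L(\chi H_I)$ span the dual space of $\mathcal K$. We obtain a solution of $\frac12\Delta_Lh=E$ of the form $h=\chi H+O(r^{3/2})$, where $H$ is a linear combination of the $H_I$.

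Now $\beta h=O(r^{1/2})$, and $\nabla^*\nabla\beta h=2\beta E=0$ by \eqref{eq:lin}. There is no non-zero $\Z_m$-invariant covector on $\C^m$, so (W2) shows that $\beta h$ is a constant $1$-form on $\R^p$. Hence $\delta^*\beta h=0$ and $\Ric'(h)=E$.
\end{proof}

\begin{cor}\label{cor:cutoff}
Assume in addition that the limit $F$ of $E$ at infinity has eigenvalues in $[\lambda,\Lambda]$. For every $\varepsilon>0$ there is a tensor $h$, compactly supported in $Y$, such that $E+\Ric'(h)$ has eigenvalues in $[\lambda-\varepsilon,\Lambda+\varepsilon]$ everywhere.
\end{cor}

\begin{proof}
Solve $\Ric'(h_0)=\lambda\gamma_0-E$ with $h_0=O(r^2)$. Let $\psi\colon\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and put $\psi_R=\psi(\log r/\log R)$. Then $|\nabla^j\psi_R|\leq Cr^{-j}/\log R$ for $j=1,2$. Therefore $E+\Ric'(\psi_Rh_0)$ differs from
\[
 \psi_R\,\lambda\gamma_0+(1-\psi_R)E
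\]
by at most $C/\log R$. On the support of $1-\psi_R$ we have $|E-F|\leq C/R$, so it suffices to take $R$ large.
\end{proof}

\subsection{Metrics on the Total Space}
Let $Z$ be a compact domain in a Riemannian $p$-manifold with metric $g_Z$; all data below are defined on a neighbourhood of $Z$. Let $\nu\to Z$ be a Euclidean vector bundle with a fibrewise orthogonal $\Z_m$-action modelled on $\C^m$, and with an invariant metric connection. Let $g^\nabla$ be the connection metric on the total space of $\nu$.

\begin{definition}
A \emph{bundle of Calabi spaces asymptotic to $\nu$} is a fibre bundle $\pi\colon\cY\to Z$ with a fibre metric $\gamma$, whose fibres are Calabi spaces, together with a fibre-preserving identification of $\cY$ and $\nu/\Z_m$ outside compact sets under which $\gamma=\eucl+O(r^{-4})$.

A connection on $\cY$ is \emph{admissible} if its horizontal lifts differ from those of $\nu$ by vertical fields of order $O(r^{-1})$, and if for every $\xi\in TZ$ the Lie derivative $k_\xi$ of $\gamma$ along the lift of $\xi$ is trace-free and divergence-free on the fibre.
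\end{definition}

Here the estimates are also required for all derivatives along $Z$, in local orthonormal frames of $\nu$. Since all fibres are Ricci-flat, $\Ric'(k_\xi)=0$ for any connection. For an admissible one we thus have $\Delta_Lk_\xi=0$.

\begin{lemma}\label{lem:connection}
There is exactly one admissible connection.
\end{lemma}

\begin{proof}
Start with a connection that agrees with that of $\nu$ near infinity, so that $k_\xi=O(r^{-4})$. Adding a vertical field $V$ to the lift of $\xi$ changes $k_\xi$ by $2\delta^*V$ and $\beta k_\xi$ by $\nabla^*\nabla V$. Hence there is exactly one $V=O(r^{-1})$ that makes $\beta k_\xi$ vanish. It is linear in $\xi$. It is smooth in the base point, because we invert a smooth family of isomorphisms of weighted spaces. The new $k_\xi$ satisfies $\Delta_Lk_\xi=0$. Its trace is harmonic and decays, so it vanishes, and then so does its divergence.
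\end{proof}

For $t>0$, let $\bar g_t=\pi^*g_Z\oplus t^2\gamma$, where the splitting is given by the admissible connection. Let $D_t(y)=ty$ be the dilation that maps the end of $\cY$ into $\nu/\Z_m$. Bundles of Eguchi--Hanson spaces with small fibres are glued in a similar way by Joyce and Karigiannis \cite{JK}.

\begin{prop}\label{prop:family}
Let $g$ be a $\Z_m$-invariant metric near the zero section of $\nu$ such that $|g-g^\nabla|\leq C|y|^2$ and $\lambda g\leq\Ric_g\leq\Lambda g$. Let $\varepsilon>0$. For every sufficiently small $\delta>0$ there are metrics $g_t$ on $\{tr\leq\delta\}\subset\cY$, defined for small $t$, with the following properties.
\begin{itemize}
\item[(i)] $(\lambda-\varepsilon)g_t\leq\Ric_{g_t}\leq(\Lambda+\varepsilon)g_t$.
\item[(ii)] As $t\to0$, $(D_t)_*g_t\to g$ smoothly on compact subsets of $\{0<|y|\leq\delta\}$.
\item[(iii)] $|g_t-\bar g_t|\leq C(tr)^2$. If $g=g^\nabla$, then $|\nabla^j(g_t-\bar g_t)|\leq C_jt^2(tr)^{-j}$ for all $j$. Here the norms refer to $\bar g_t$, and the constants do not depend on $t$ or $\delta$.
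\end{itemize}
If a compact Lie group preserves the data, then $g_t$ can be chosen invariant.
\end{prop}

\begin{proof}
We first compute the Ricci curvature of $\tilde g_t=\bar g_t+\chi(r)D_t^*(g-g^\nabla)$.

Fix $z_0\in Z$ and normal coordinates $z$ centred at $z_0$. Trivialise $\cY$ near $z_0$, using an equivariant orthonormal trivialisation of $\nu$ near infinity. Write the horizontal lift of $\partial/\partial z^i$ as $\partial/\partial z^i-A_i$, where $A_i=O(r)$ is vertical. After the substitution $z=tx$,
\[
 t^{-2}\bar g_t=(g_Z)_{ij}(tx)\,dx^idx^j+\gamma_{tx}\bigl(dy+tA_i(tx)dx^i,\;dy+tA_j(tx)dx^j\bigr).
\]
Since $g-g^\nabla$ is smooth and vanishes to second order, Taylor's formula gives
\begin{equation}\label{eq:taylor}
 t^{-2}\tilde g_t=\gamma_0+t\gamma_1+t^2\gamma_2+O(t^3r^3),\qquad \gamma_j=O(r^j),
\end{equation}
on the set where $|x|\leq r$ and $tr$ is small. Here $\gamma_0$ is the product metric on $\R^p\times\cY_{z_0}$, each derivative in $x$ or $y$ gains a factor $r^{-1}$, and the constants are uniform in $z_0$.

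Put $k_i=\partial_{z^i}\gamma-\mathcal L_{A_i}\gamma$. With all coefficients evaluated at $z_0$, we have
\[
 \gamma_1=x^ik_i+\mathcal L_{x^iA_i}\gamma_0 .
\]
By admissibility, $x^ik_i$ is trace-free, divergence-free and in the kernel of $\Delta_L$ on the product. Thus $\Ric'(\gamma_1)=0$, and \eqref{eq:taylor} yields
\begin{equation}\label{eq:ricexp}
 \Ric(t^{-2}\tilde g_t)=t^2\bigl(E_{z_0}+O(tr)\bigr)
\end{equation}
for a tensor $E_{z_0}$ on $\R^p\times\cY_{z_0}$. We check that Corollary \ref{cor:cutoff} applies to it.

The coefficients of $t^{-2}\tilde g_t$ are smooth functions of $(t,tx,y)$. Those of its Ricci tensor therefore have the form $P(t,tx,y)$ with $P$ smooth. As \eqref{eq:ricexp} holds for every centre, $P(t,z,y)$ is divisible by $t^2$. Hence $E_{z_0}=\frac12\partial_t^2P(0,0,y)$ does not depend on $x$, and it depends smoothly on $z_0$. The coefficient of $t^2$ in the contracted Bianchi identity gives $\beta E_{z_0}=0$. Finally, $t^{-2}D_t^*g$ has an expansion like \eqref{eq:taylor}, whose coefficients differ from $\gamma_j$ by $O(r^{j-2})$. The coefficient of $t^2$ in its Ricci tensor is the constant form $\Ric_g(z_0)$. So, uniformly in $z_0$,
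\begin{equation}\label{eq:Elimit}
 E_{z_0}=\Ric_g(z_0)+O(r^{-2}).
\end{equation}

We regard the $E_z$ as one symmetric form $E$ on the bundle $\pi^*TZ\oplus T^{\mathrm{vert}}\cY$. On such forms, we let $\Ric'$ act separately over each point $z$, as the operator of $T_zZ\times\cY_z$. This action is linear over functions on $Z$.

For each $z_0$, Corollary \ref{cor:cutoff} gives a compactly supported $h_{z_0}$ such that $E_{z_0}+\Ric'(h_{z_0})$ has eigenvalues in $[\lambda-\varepsilon/4,\Lambda+\varepsilon/4]$. Extend it to nearby fibres by a trivialisation. By continuity and \eqref{eq:Elimit}, the eigenvalues there lie in $[\lambda-\varepsilon/2,\Lambda+\varepsilon/2]$. This condition is convex. A partition of unity on $Z$ thus gives a smooth, compactly supported form $h$ on $\cY$ for which $E+\Ric'(h)$ satisfies it everywhere. For the same reason, we may average $h$ over a compact symmetry group. The connection is invariant by uniqueness, and we choose $r$ invariant.

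Let $h_t$ be the tensor on $\cY$ that corresponds to $h$ under $(\xi,V)\mapsto\xi^{\mathrm{hor}}+t^{-1}V$, and set $g_t=\tilde g_t+t^2h_t$. In \eqref{eq:taylor}, this adds the restriction of $h$ to $\gamma_2$ and leaves $\gamma_0$ and $\gamma_1$ unchanged. In \eqref{eq:ricexp}, it therefore replaces $E$ by $E+\Ric'(h)$. Evaluating at $x=0$ and undoing the rescaling, we see that the Ricci eigenvalues of $g_t$ differ from the eigenvalues of $E+\Ric'(h)$ by at most $Ctr\leq C\delta$. This proves (i) for small $\delta$. Properties (ii) and (iii) follow from the formula for $g_t$, the asymptotics of $\gamma$ and of the connection, and the compactness of the support of $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Two invariant fibre metrics on $\nu$ differ by a positive, equivariant automorphism. After a homotopy, we may thus assume that $J$ is orthogonal. Identify a neighbourhood of $Z$ with a disc bundle in $\nu$ by the exponential map. The fixed set $Z$ is totally geodesic, so $|g-g^\nabla|\leq C|y|^2$ for the normal connection. This connection need not preserve $J$.

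Let $\cY$ be the bundle with fibre $Y$ associated with the unitary frame bundle of $(\nu,J)$, and apply Proposition \ref{prop:family}. Interpolate between $(D_t)_*g_t$ and $g$ on $\{\delta/2\leq|y|\leq\delta\}$ with a fixed radial cut-off function. By (i) and (ii), the resulting invariant metric $\hat g$ on $X_J$ satisfies the Ricci bounds when $t$ is small.

For the diameter, fix a small $\eta>0$ before choosing $\delta$, and let $K$ be the complement of the open $\eta$-neighbourhood of $Z$. Since $Z$ has codimension at least two, any two points of $K$ are joined in $X\setminus Z$ by a path of length at most $\diam g+\eta$. By compactness, these paths can be chosen outside the $\delta$-neighbourhood of $Z$ if $\delta$ is small. By (iii), every other point of $X_J$ is joined to $K/\Z_m$, within its fibre, by a path of length at most $3\eta$ if $t$ is small. Hence $\diam\hat g\leq\diam g+7\eta$.
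\end{proof}

\begin{lemma}\label{lem:pi1}
If $X$ is simply connected, then so is $X_J$.
\end{lemma}

\begin{proof}
The space $X\setminus Z$ is simply connected. So the fundamental group of $(X\setminus Z)/\Z_m$ is generated by a loop in a link $S^{d-1}/\Z_m$, and this loop contracts in $Y$. The complement of $(X\setminus Z)/\Z_m$ in $X_J$ has codimension two.
\end{proof}

\section{Comparing Two Resolutions}\label{sec:compare}

Let $X$ be a closed, oriented manifold of dimension $4k\geq8$ with an involution whose fixed set has codimension four. Let $J$ be a complex structure on the normal bundle. Let $\Sigma$ be an oriented component of the fixed set over which $(\nu,J)=L_1\oplus L_2$ is a sum of complex line bundles, with first Chern classes $a$ and $b$. Define $J'$ by changing the sign of $J$ on $L_2$, over $\Sigma$ only. We say that $X_{J'}$ is obtained from $X_J$ by \emph{reversal along $\Sigma$}.

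\begin{lemma}\label{lem:compare}
There is a closed, oriented manifold $W=W(\Sigma;L_1,L_2)$ such that $[X_J]-[X_{J'}]=\pm[W]$ in $\Omega_{4k}$. The sign does not depend on the choice of $J$ over the other components. Every Pontryagin number of $W$ is the integral over $\Sigma$ of a universal polynomial in $a$, $b$ and the Pontryagin classes of $\Sigma$. Moreover,
\[
 \sign W=-2\sign\Sigma,\qquad
 s_k(W)=-\sum_{i+j=k-1}\left(4^k+\binom{2k}{2i+1}\right)\int_\Sigma a^{2i}b^{2j}.
\]
\end{lemma}

\begin{proof}
Let $U$ and $U'$ be the blow-ups of the closed unit ball in $\C^2/{\pm1}$ for the complex structures $(i,i)$ and $(i,-i)$. With their complex orientations, both have signature $-1$, and they induce opposite orientations on their common boundary. So $F=U\cup U'$ is a closed, oriented manifold of signature $-2$, on which the diagonal torus $T^2$ acts. Let $W\to\Sigma$ be the bundle with fibre $F$ associated with $(L_1,L_2)$.

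The manifolds $X_J$ and $X_{J'}$ arise by attaching the two halves of $W$ to the same manifold with boundary. Their difference is therefore cobordant to $\pm W$. The sign records whether the orientations of $\Sigma$ and $(\nu,J)$ combine to that of $X$. As the structure group is connected, the signature is multiplicative \cite{CHS}. The statement on Pontryagin numbers follows from integration over the fibre.

The torus has two fixed points in $U$, with weights $(2a,b-a)$ and $(2b,a-b)$. The weights in $U'$ are obtained by replacing $b$ with $-b$. The class $s_k$ is additive and vanishes on $T\Sigma$ for degree reasons. The localisation formula \cite{AB} thus gives $s_k(W)=\int_\Sigma\bigl(e(a,b)+e(a,-b)\bigr)$, where
\[
 e(a,b)=\frac{(2a)^{2k}+(b-a)^{2k}}{2a(b-a)}+\frac{(2b)^{2k}+(a-b)^{2k}}{2b(a-b)}
 =-2^{2k-1}\,\frac{a^{2k-1}-b^{2k-1}}{a-b}+\frac{(a-b)^{2k}}{2ab}.
\]
The sum $e(a,b)+e(a,-b)$ is twice the part of this expression that is even in $b$, which is the stated polynomial.
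\end{proof}

\section{Twisted Eguchi--Hanson Bundles}\label{sec:twist}

We now make the classes $a$ and $b$ large without affecting the geometric bounds. If $H$ is a complex line bundle over $S^2$, then $H\oplus H^{-1}$ is trivial. Conjugating the second summand gives a non-constant complex structure on the trivial bundle of real rank four. For $H$ of degree $\pm1$, the corresponding resolution is the Eguchi--Hanson bundle of \cite[Section 4]{CGH}.

\begin{definition}
A family of closed, simply connected, oriented Riemannian $n$-manifolds is \emph{uniform} if $|\Ric|$ and the diameter are uniformly bounded, and if one fixed Riemannian $n$-disc embeds isometrically in all its members.
\end{definition}

After a common rescaling, a uniform family lies in some $\cM(n,D,v)$.

\begin{prop}\label{prop:twist}
For each $k\geq2$ there are a class $w_k\in\Omega_{4k}\otimes\Q$ with $s_k(w_k)\neq0$ and $\sign w_k=0$, and manifolds $M_{k,N}$ and $M_{k,N}'$ for $N\in\Z$, such that
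\[
 [M_{k,N}]-[M_{k,N}']=Nw_k\quad\text{in }\Omega_{4k}\otimes\Q .
\]
Their Betti numbers are bounded in terms of $k$. For every $\varepsilon\in(0,1)$ they carry metrics with $(1-\varepsilon)g\leq\Ric_g\leq(1+\varepsilon)g$, and these form a uniform family as $N$ and $\varepsilon$ vary.
\end{prop}

\begin{proof}
Put $l=2k-2$ and $Z=(S^2)^l$. For $1\leq j\leq l$, let $H_j$ be a line bundle pulled back from the $j$-th factor, of degree $N$ if $j=1$ and of degree one otherwise. Give $X_0=Z\times S^4$ the product of round metrics with $\Ric_g=g$. The cyclic group $G_0$ of order $2^{l+1}$ acts on $S^4\subset\C^2\oplus\R$ by scalars on $\C^2$.

For $0\leq j\leq l$, we construct a manifold $X_j$ with an action of the cyclic group $G_j$ of order $2^{l+1-j}$ that has the following property:
\begin{itemize}
\item[$(*)$] The action is free outside a disjoint union of fixed copies of $Z$. The normal bundle of each copy has the form $L\oplus L$, for a complex line bundle $L$, and $G_j$ acts on it by scalars.
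\end{itemize}
This holds for $X_0$, with $L$ trivial. Assume it holds for some $j<l$, and put $H=H_{j+1}$. Over each fixed component, choose a complex isomorphism $L\oplus L\cong LH\oplus LH^{-1}$, and let $J=(i,-i)$ in this splitting. Then
\[
 (\nu,J)=L_1\oplus L_2,\qquad L_1=LH,\quad L_2=L^{-1}H,
\]
and $\zeta\in G_j$ acts by $(\zeta,\zeta^{-1})$. Let $X_{j+1}=(X_j)_J$ be the resolution for the subgroup $\{\pm1\}$, and let $G_{j+1}=G_j/{\pm1}$.

The group $G_{j+1}$ acts freely outside the sections $\mathbb P(L_1)$ and $\mathbb P(L_2)$ of the exceptional sets. The normal bundle of $\mathbb P(L_1)$ is $L_1^2\oplus L_1^{-1}L_2=L^2H^2\oplus L^{-2}$, on which $\zeta$ acts by $(\zeta^2,\zeta^{-2})$. After conjugating the second summand, the action is scalar and the bundle is
\[
 L^2H^2\oplus L^2=L^2H\otimes(H\oplus H^{-1})\cong L^2H\oplus L^2H .
\]
In the same way, the normal bundle of $\mathbb P(L_2)$ becomes $L^2H^{-1}\oplus L^2H^{-1}$. So $(*)$ holds for $X_{j+1}$.

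The involution of $X_l$ has a fixed component $\Sigma\cong Z$ for which $u=c_1(L)$ equals $\sum_j2^{l-j}c_1(H_j)$. Hence
\[
 \int_\Sigma u^l=l!\,2^{l(l-1)/2}\,N .
\]
Let $M_{k,N}$ be the resolution of $X_l/\Z_2$ defined by the complex structures in $(*)$, and let $M_{k,N}'$ be its reversal along $\Sigma$. We orient them so that their difference is $W(Z;L,L)$. The Pontryagin classes of $Z$ vanish. By Lemma \ref{lem:compare}, each Pontryagin number of the difference is thus a fixed multiple of $\int u^l$, so its rational class has the form $Nw_k$. The same lemma gives $s_k(w_k)\neq0$, since $a=b=u$ and all coefficients have the same sign. It also gives $\sign w_k=-2\sign Z=0$.

As a smooth construction, each step can be carried out fibrewise over $Z$. So $M_{k,N}$ and $M'_{k,N}$ are bundles over $Z$ whose fibres do not depend on $N$, and this bounds their Betti numbers. They are simply connected by Lemma \ref{lem:pi1}. The metrics are obtained from $l+1$ applications of Theorem \ref{thm:D}, each with error at most $\varepsilon/(l+1)$. A closed disc in $X_0$ that is disjoint from its translates can be left untouched in all steps.
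\end{proof}

The last step follows the cobordism argument of \cite{Ko}. By Section \ref{sec:prelim}, $\Omega_*\otimes\Q$ is the polynomial ring on $[\CP^2],w_2,w_3,\dots$, and the kernel of the signature is the ideal generated by the $w_j$. Therefore
\begin{equation}\label{eq:kernel}
 \ker\bigl(\sign\colon\Omega_{4k}\otimes\Q\to\Q\bigr)=\operatorname{span}\{w_j\cdot[V]\},
\end{equation}
where $2\leq j\leq k$, and $V$ runs over the $4(k-j)$-dimensional products of complex projective spaces.

\begin{proof}[Proof of Theorem \ref{thm:C}]
The signature is bounded by the Betti numbers. If a linear combination $P$ is not a multiple of the signature, then $P(w_j\cdot[V])\neq0$ for one of the finitely many classes in \eqref{eq:kernel}. Give $V$ a metric with $\Ric_g=g$. The manifolds $M_{j,N}\times V$ and $M_{j,N}'\times V$ satisfy the required bounds, with $v$ and $b$ depending only on $k$. The values of $P$ on them differ by $N\cdot P(w_j\cdot[V])$.
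\end{proof}

\section{Lefschetz Fibrations with Bounded Ricci Curvature}\label{sec:lef}

To change the signature, we need unbounded Betti numbers. For this purpose we allow the Eguchi--Hanson fibres to degenerate.

\begin{prop}\label{prop:lef}
For $N\geq1$ there are closed, simply connected Riemannian $6$-manifolds $T_N$ with isometric $\mathrm O(3)$-actions such that
\begin{itemize}
\item[(i)] $|\Ric|$ and the diameter are bounded independently of $N$, and all $T_N$ contain the same non-empty open Riemannian $\mathrm O(3)$-manifold;
\item[(ii)] the element $-1\in\mathrm O(3)$ has exactly $2N$ fixed points, and the fixed set of a rotation of order three is a surface;
\item[(iii)] the Euler characteristic of $T_N$ is $8-2N$.
\end{itemize}
\end{prop}

\subsection{The Local Model}
Let $f(z)=z_1^2+z_2^2+z_3^2$ on $\C^3$, and put $Q_s=f^{-1}(s)$ and $\phi=(|z|^2+|f|)^{1/2}$. The form $\ddb\phi$ makes $Q_0$ the flat cone $\C^2/{\pm1}$. On $Q_s$ with $s\neq0$ it is the K\"ahler form of an Eguchi--Hanson metric. Its volume form is a constant multiple of $\Omega_s\wedge\bar\Omega_s$, where $\Omega_s=dz_1dz_2dz_3/df$, and the constant does not depend on $s$, see \cite{L1}. We identify the ends of $Q_0$ and $Q_s$ by the $\mathrm O(3)$-equivariant map
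\begin{equation}\label{eq:chart}
 \xi\longmapsto z=\xi+\frac{s\,\bar\xi}{2|\xi|^2},\qquad \xi\in Q_0,\quad 2|\xi|^2>|s| .
\end{equation}
The radius $r$ of the cone is a constant multiple of $|\xi|^{1/2}$.

\begin{lemma}\label{lem:quadrics}
Over any compact domain in $\C\setminus\{0\}$, the map $f$ is a bundle of Eguchi--Hanson spaces asymptotic to the trivial bundle. Its admissible connection is the $\ddb\phi$-orthogonal complement of the fibres. The horizontal part of $\ddb\phi$ is $c\cdot i\,ds\wedge d\bar s$ with $c=O(r^{-2})$.
\end{lemma}

\begin{proof}
In the coordinates $(s,\xi)$, we have $\phi=|\xi|+|s|/(2|\xi|)$. Consider the region where $|\xi|$ is close to $1$ and $s$ is small. The complex structure of $\C^3$ is smooth there, also at $s=0$, and $s$ is holomorphic. So the vertical part of $\ddb\phi$ differs from the flat form by $O(|s|)$, the mixed part is $O(1)$, and the coefficient of $ds\wedge d\bar s$ is $O(|s|^{-1})$. These bounds persist under derivatives in $\xi$ and under $s\partial_s$ and $\bar s\partial_{\bar s}$. The scaling $(s,\xi)\mapsto(\tau^4s,\tau^2\xi)$ multiplies $\phi$ by $\tau^2$. For $s$ in a compact subset of $\C\setminus\{0\}$, it follows that the fibre metric is $\eucl+O(r^{-4})$, that the horizontal lift of $\partial_s$ is $\partial_s+O(r^{-3})$, and that $c=O(r^{-2})$.

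The remaining condition is the harmonicity of horizontal lifts, familiar from families of K\"ahler--Einstein metrics \cite{Sch}. In local holomorphic coordinates $(s,\zeta^1,\zeta^2)$, the lift of $\partial_s$ is $\partial_s-\phi^{\bar\mu\alpha}\phi_{s\bar\mu}\partial_\alpha$. Parallel transport preserves the K\"ahler forms of the fibres, because $\ddb\phi$ is closed. So the variation of the fibre metric along this lift is a multiple of the $(0,2)$-tensor $\nabla_{\bar\alpha}\nabla_{\bar\mu}\phi_s$, and it is trace-free. As the fibres are Ricci-flat, its divergence is a multiple of the fibrewise $\bar\partial$ of
\[
 \phi^{\bar\mu\alpha}\phi_{s\alpha\bar\mu}=\partial_s\log\det(\phi_{\alpha\bar\mu}).
\]
This function is holomorphic, since $\det(\phi_{\alpha\bar\mu})$ is the squared modulus of a holomorphic function of $(s,\zeta)$.
\end{proof}

Near a singular fibre, we use the Calabi--Yau metric on $\C^3$ constructed by Li \cite{L1}; see also \cite{CR,Sz}. It is used to model nodal fibres in \cite{L2}. Put $\rho=\bigl(|f|^2+(|z|^2+1)^{1/2}\bigr)^{1/2}$.

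\begin{theorem}[{Li \cite{L1}, \cite[Section 2]{L2}}]\label{thm:Li}
There is a smooth function
\[
 \Psi=\tfrac12|f|^2+(|z|^2+\rho)^{1/2}+u
\]
on $\C^3$ such that $\ddb\Psi$ is a complete K\"ahler metric whose volume form is a constant multiple of the Euclidean one. With respect to this metric, on $\{|z|\geq1\}$, the function $\rho$ is comparable to the distance from the origin, and
\[
 |\nabla^ju|\leq C_j\,\rho^{-1/2}\,|z|^{-j/2}\qquad\text{for all }j\geq0 .
\]
\end{theorem}

In the notation of \cite{L2}, the estimate says that $u\in C^{j,\alpha}_{\delta,0}$ for $\delta=-1/2$; it holds for every $\delta>-1$. The metric is $\mathrm O(3)$-invariant. Indeed, for $A\in\mathrm O(3)$ the functions $\Psi$ and $\Psi\circ A$ solve the same Monge--Amp\`ere equation and their difference tends to zero at infinity, so they agree by the maximum principle.

\subsection{Construction of the Fibrations}

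\begin{proof}[Proof of Proposition \ref{prop:lef}]
Fix a metric $g_B$ on $B=S^2$ that equals $|dw|^2$ on a disc with complex coordinate $w$. Choose a smooth function $s\colon B\to\C$ with exactly $2N$ zeros $w_j$, all in this disc. We require $s=w-w_j$ near $N$ of them and $s=\bar w-\bar w_j$ near the others. This is possible because the local degrees add up to zero. The space
\[
 \mathcal Q=\{(w,z)\in B\times\C^3: f(z)=s(w)\}
\]
is a smooth $\mathrm O(3)$-manifold. Over a small disc around $w_j$, the coordinate $z$ identifies it with an open subset of $\C^3$, and $g_B=|df|^2$ there. By \eqref{eq:chart}, the end of $\mathcal Q$ is that of $B\times Q_0$. Let $g$ be the product metric on $B\times Q_0$.

Let $K\subset Q_1$ be a large sublevel set of $r$. Glue it to the unit ball of $Q_0$ along the boundary, and fix an invariant metric on $K$ that smoothly continues the flat one. For small $t$, the dilation $D_t$ lets us form
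\[
 T_N=\{tr\leq1\}\cup(B\times K),\qquad\text{where }\{tr\leq1\}\subset\mathcal Q .
\]

We first check the topological statements. The element $-1$ fixes only the points $(w_j,0)$. A rotation of order three about the first axis fixes the surface $\{z_2=z_3=0\}$ in $\mathcal Q$ and two copies of $B$ in $B\times K$. The regular fibres of $T_N\to B$ are unions of two disc bundles over $S^2$. They are simply connected and have Euler characteristic $4$, while the $2N$ singular fibres have Euler characteristic $3$. This gives (ii) and (iii). Any loop can be moved off the singular fibres and then into a section $B\times\{\mathrm{pt}\}\subset B\times K$. So $T_N$ is simply connected.

We now construct the metric. Choose $a\in(0,1)$ so small that the discs $B_{3a}(w_j)$ are flat and disjoint, and that $s$ has its standard form on them. Over $Z=B\setminus\bigcup_jB_a(w_j)$, the space $\mathcal Q$ is the pull-back of the bundle in Lemma \ref{lem:quadrics}, and the pulled-back connection is admissible. Proposition \ref{prop:family} with $\varepsilon=1$ gives $\delta\in(0,1)$ and invariant metrics $g_t$ on the part of $\{tr\leq\delta\}$ over $Z$. Their Ricci curvature is bounded in terms of $g_B$ alone. The constants in the next three paragraphs may depend on $N$, $a$ and $\delta$, but not on $t$.

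Over $B_{2a}(w_j)$, let $g_t'$ be the Ricci-flat metric with potential $\mu^{-2}\Psi(\mu^{1/2}z)$, where $\mu=t^{-4/3}$. This potential equals
\begin{equation}\label{eq:scaled}
 \tfrac12|f|^2+t^2(|z|^2+\rho_t)^{1/2}+u_t,\qquad
 \rho_t=\bigl(|f|^2+(t^4|z|^2+\mu^{-4})^{1/2}\bigr)^{1/2},
\end{equation}
where $u_t(z)=\mu^{-2}u(\mu^{1/2}z)$. If $|f|\geq a$ or $tr\geq\delta/2$, then $\rho(\mu^{1/2}z)=\mu\rho_t$ is comparable to $\mu$, and $|z|$ is comparable to $r^2$. Theorem \ref{thm:Li} then gives
\[
 |\nabla^ju_t|\leq C\mu^{-5/2}(tr)^{-j}=Ct^{10/3}(tr)^{-j}.
\]

We compare $g_t$ and $g_t'$ over the annulus $a\leq|f|\leq2a$. There $0\leq\rho_t-|f|\leq Ct^2|z|$. So the middle term of \eqref{eq:scaled} differs from $t^2\phi$ by at most $Ct^4$, and each derivative again costs a factor $(tr)^{-1}$. By Lemma \ref{lem:quadrics}, the metric with potential $\frac12|f|^2+t^2\phi$ is $\bar g_t+2t^2c\,|df|^2$. Together with Proposition \ref{prop:family}(iii) and $r\geq1$, this shows that $\kappa=g_t'-g_t$ satisfies
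\[
 |\nabla^j\kappa|\leq C\bigl(t^2+t^{10/3}(tr)^{-2}\bigr)(tr)^{-j}\leq Ct^{1/3}(tr)^{1-j}.
\]
Let $\theta(w)$ be a cut-off function that equals $1$ near $|f|=a$ and $0$ near $|f|=2a$. We have $|\nabla\theta|\leq C$ and $|\nabla^2\theta|\leq C(tr)^{-1}$, and the curvature of $g_t$ is at most $C(tr)^{-2}$. Expanding the Ricci tensor at $g_t$, we find that $\Ric(g_t+\theta\kappa)$ differs from $(1-\theta)\Ric(g_t)+\theta\Ric(g_t')$ by at most
\[
 C\bigl(|\nabla\kappa|+(tr)^{-1}|\kappa|+|\kappa||\nabla^2\kappa|+|\nabla\kappa|^2+(tr)^{-2}|\kappa|^2\bigr)\leq Ct^{1/3}.
\]
Thus $g_t$, $g_t+\theta\kappa$ and $g_t'$ combine to an invariant metric on all of $\{tr\leq\delta\}$.

On $\{\delta/2\leq tr\leq\delta\}$ this metric converges smoothly to $g$ after dilation. For $g_t$, this is Proposition \ref{prop:family}(ii). For $g_t'$, use the dilated coordinate $\xi'=t^2\xi$. We have $t^2z=\xi'+t^4s\bar\xi'/(2|\xi'|^2)$, so the holomorphic embedding $(f,t^2z)$ converges smoothly to the inclusion of $\C\times Q_0$ in $\C\times\C^3$. The potential \eqref{eq:scaled} converges smoothly to $\frac12|s|^2+|\xi'|$, which is the potential of $g$. We may therefore interpolate to $g$ in this region, and use the product metrics on $\{\delta\leq tr\leq1\}$ and $B\times K$.

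For each $N$, choose $t$ so small that both interpolation errors are at most $1$. The Ricci curvature of $T_N$ is then bounded independently of $N$. So is the diameter. Indeed, a point over $Z$ is at bounded distance from $B\times K$ within its fibre. By Theorem \ref{thm:Li}, the part of $\{tr\leq\delta\}$ over $B_a(w_j)$ lies in a ball of radius $C(a+\delta)\leq2C$ in the rescaled $\C^3$, with a universal constant $C$. Each of its points is therefore at bounded distance from its boundary. Finally, all $T_N$ contain the interior of $B\times K$.
\end{proof}

\section{Cobordism Classes of the Resolutions}\label{sec:top}

We turn the fixed points in Proposition \ref{prop:lef} into singular sets of non-zero signature. Let $W_0=W(\CP^2;\mathcal O(-3),\mathcal O)$. By Lemma \ref{lem:compare}, this $8$-manifold has signature $-2$.

\begin{prop}\label{prop:sign}
There is a uniform family of $8$-manifolds such that every integer multiple of $[W_0]\in\Omega_8$ is the difference of the classes of two of its members.
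\end{prop}

\begin{proof}
Consider the Riemannian product of $T_N$ with the round $S^2$. Let $\vartheta$ act on $T_N$ by a rotation of order three, and on $S^2$ by the rotation through $2\pi/3$ about the poles. Let $\tau$ act on $T_N$ by $-1$, and on $S^2$ by the rotation through $\pi$ about the poles. These isometries generate a group $G\cong\Z_6$.

The fixed set $Z$ of $\vartheta$ is a surface, so it has codimension six. Its normal bundle has a unique complex structure $J$ for which $\vartheta$ acts as $e^{2\pi i/3}$, and $J$ is $G$-invariant. Let $X_N=(T_N\times S^2)_J$ be the resolution with $m=3$. It inherits the involution $\tau$.

We determine the fixed set of $\tau$ in $X_N$. If $q\in T_N\times S^2$ satisfies $\tau q=\vartheta^jq$, then $q$ is fixed by $(\tau\vartheta^{-j})^3=\tau$. There are exactly $4N$ such points, and they lie in $Z$. At each of them, $\tau$ acts as $-1$ on the tangent space. It therefore acts trivially on the exceptional fibre $\mathbb P(\nu_q)$. So the fixed set in $X_N$ consists of $4N$ copies of $\CP^2$, each with normal bundle
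\[
 \mathcal O(-3)\oplus T_qZ\cong\mathcal O(-3)\oplus\mathcal O .
\]

Now resolve $X_N/\tau$, with or without reversal along each of these components. By Lemma \ref{lem:compare}, we can label the two choices at each component so that passing from the first to the second adds $[W_0]$. Hence $j[W_0]$ is the difference of two such resolutions whenever $|j|\leq4N$.

These manifolds are simply connected by Lemma \ref{lem:pi1}. Two applications of Theorem \ref{thm:D} give them metrics whose Ricci curvature and diameter are bounded independently of $N$. A closed disc in the interior of $B\times K\times S^2$ that is disjoint from its $G$-translates can be left untouched, so the family is uniform.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Call a subset of $\Omega_n$ \emph{uniform} if its elements are represented by the members of a uniform family. By surgery, every class has a simply connected representative, and we can give it a metric that contains a Euclidean unit disc. So finite sets are uniform.

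If $S$ and $S'$ are uniform, then so are $-S$ and $S+S'$. For the sum, we form connected sums inside the two distinguished discs. We use a fixed metric on the neck for each of the finitely many choices of orientations, and we leave a smaller disc untouched. The product of a uniform family with a fixed closed, simply connected manifold is also uniform.

If $4$ does not divide $n$, then $\Omega_n$ is finite and we are done. Let $n=4k\geq8$. By \eqref{eq:kernel}, the space $\Omega_n\otimes\Q$ is spanned by the finitely many classes $w_j\cdot[V]$ together with $[W_0]\cdot[\CP^2]^{k-2}$, which has signature $-2$. For each of these classes $\alpha$, Proposition \ref{prop:twist} or Proposition \ref{prop:sign} gives a uniform set whose image in $\Omega_n\otimes\Q$ contains $\Z\alpha$. The sum $S$ of these sets is uniform, and its image contains a lattice of full rank. Since $\Omega_n$ is finitely generated, $\Omega_n=S+S'$ for a finite set $S'$. Thus $\Omega_n$ is uniform, and a rescaling completes the proof.
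\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
If the Euler characteristic does not occur in the linear combination, the claim follows from Theorem \ref{thm:A}, because the Pontryagin numbers are linearly independent on $\Omega_n$. Otherwise, use the uniform family $T_N$ if $n=6$, and $T_N\times S^{n-6}$ if $n\geq8$. Its Pontryagin numbers vanish, and its Euler characteristic is unbounded by Proposition \ref{prop:lef}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} M.~T. Anderson and J. Cheeger, \emph{Diffeomorphism finiteness for manifolds with Ricci curvature and $L^{n/2}$-norm of curvature bounded}, Geom. Funct. Anal. 1 (1991).

\bibitem{AB} M.~F. Atiyah and R. Bott, \emph{The moment map and equivariant cohomology}, Topology 23 (1984).

\bibitem{BH} C. B\"ar and B. Hanke, \emph{Local flexibility for open partial differential relations}, Comm. Pure Appl. Math. 75 (2022).

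\bibitem{Ba} R. Bartnik, \emph{The mass of an asymptotically flat manifold}, Comm. Pure Appl. Math. 39 (1986).

\bibitem{Bi} O. Biquard, \emph{D\'esingularisation de m\'etriques d'Einstein. I}, Invent. Math. 192 (2013).

\bibitem{Ca} E. Calabi, \emph{M\'etriques k\"ahl\'eriennes et fibr\'es holomorphes}, Ann. Sci. \'Ec. Norm. Sup\'er. 12 (1979).

\bibitem{CN} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).

\bibitem{CHS} S.~S. Chern, F. Hirzebruch and J.-P. Serre, \emph{On the index of a fibered manifold}, Proc. Amer. Math. Soc. 8 (1957).

\bibitem{CR} R.~J. Conlon and F. Rochon, \emph{New examples of complete Calabi--Yau metrics on $\C^n$ for $n\geq3$}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).

\bibitem{CGH} D. Crowley, S. Goette and T. Hertl, \emph{Path components of $\mathrm G_2$-moduli spaces may be non-aspherical}, arXiv preprint (2025).

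\bibitem{DT} A. Dessai and W. Tuschmann, \emph{Nonnegative curvature and cobordism type}, Math. Z. 257 (2007).

\bibitem{Ga} S. Gallot, \emph{In\'egalit\'es isop\'erim\'etriques, courbure de Ricci et invariants g\'eom\'etriques. II}, C. R. Acad. Sci. Paris 296 (1983).

\bibitem{JN} W. Jiang and A. Naber, \emph{$L^2$ curvature bounds on manifolds with bounded Ricci curvature}, Ann. of Math. 193 (2021).

\bibitem{JK} D. Joyce and S. Karigiannis, \emph{A new construction of compact torsion-free $\mathrm G_2$-manifolds by gluing families of Eguchi--Hanson spaces}, J. Differential Geom. 117 (2021).

\bibitem{Ko} D. Kotschick, \emph{Pontryagin numbers and nonnegative curvature}, J. Reine Angew. Math. 646 (2010).

\bibitem{L1} Y. Li, \emph{A new complete Calabi--Yau metric on $\C^3$}, Invent. Math. 217 (2019).

\bibitem{L2} Y. Li, \emph{A gluing construction of collapsing Calabi--Yau metrics on K3 fibred 3-folds}, Geom. Funct. Anal. 29 (2019).

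\bibitem{LM} R.~B. Lockhart and R.~C. McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa 12 (1985).

\bibitem{Lu} D. Luckhardt, \emph{A volume comparison theorem for characteristic numbers}, arXiv:2005.06884.

\bibitem{MS} J. Milnor and J. Stasheff, \emph{Characteristic Classes}, Princeton University Press, 1974.

\bibitem{MV} P. Morteza and J. Viaclovsky, \emph{The Calabi metric and desingularization of Einstein orbifolds}, J. Eur. Math. Soc. 22 (2020).

\bibitem{Oz} T. Ozuch, \emph{Noncollapsed degeneration of Einstein 4-manifolds II}, Geom. Topol. 26 (2022); arXiv:1909.12960.

\bibitem{Pe} G. Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, in: Comparison Geometry, MSRI Publ. 30, 1997.

\bibitem{Sch} G. Schumacher, \emph{Positivity of relative canonical bundles and applications}, Invent. Math. 190 (2012).

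\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Degenerations of $\C^n$ and Calabi--Yau metrics}, Duke Math. J. 168 (2019).

\bibitem{We} G. Wei, \emph{Manifolds with a lower Ricci curvature bound}, arXiv:math/0612107.

\end{thebibliography}

\end{document}
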